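\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sk}{\mathsf k}
\newcommand{\tp}{^{\mathsf T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal resonance-free region]{The optimal resonance-free region in scattering by a smooth strictly convex obstacle}
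\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the resonance-free region of a smooth strictly convex obstacle, with Robin, Neumann or Dirichlet boundary conditions, in terms of a minimization problem over geodesic segments of the boundary. For a generic obstacle the region is
$\Im\zeta>-S|\zeta|^{1/3}-M|\zeta|^{1/9}(\log|\zeta|)^{2/3}$, $|\zeta|>C_M$, with $M$ arbitrary. The result is optimal: for generic smooth data, $M$ cannot be replaced by a function tending to infinity. In particular the constant $S$ of Harg\'e--Lebeau and Jin is generically sharp, and the larger constant known for analytic obstacles is false for smooth ones.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $\cO\subset\RR^n$, $n\ge2$, be a bounded convex open set whose boundary $X$ is smooth and has positive principal curvatures. Let $\nu$ be its outer normal. We consider $-\Delta$ on $\RR^n\setminus\cO$ with one of the boundary conditions
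\[
\text{(R)}\quad \partial_\nu u+\gamma u=0,\quad\gamma\in C^\infty(X;\RR),\qquad\qquad\text{(D)}\quad u=0 .
\]
The resonances are the poles of the continuation of the Green function of $-\Delta-\zeta^2$ from $\Im\zeta>0$. By symmetry we only consider $|\arg\zeta|<\pi/2$.

Let $-\mu_1>-\mu_2$ be the first two zeros of $Ai'$ in case (R), and of $Ai$ in case (D). Let $Q(y,\eta)$ be the second fundamental form of $X$, viewed as a function on $T^*X$, and let $\varphi^\tau=\exp(\tau\sH)$ be the geodesic flow. Put
\[
a=2^{-\frac13}\cos\left(\tfrac\pi6\right)\mu_1Q^{\frac23},\qquad S=\min_{S^*X}a,\qquad
I(T)=\min_{\rho\in S^*X}\int_0^Ta(\varphi^\tau\rho)\,d\tau .
\]

There are no resonances in $\Im\zeta>-S|\zeta|^{1/3}+C$. For (D) the cubic region is due to Harg\'e--Lebeau \cite{HL}, see also Sj\"ostrand--Zworski \cite{SZ1}; for (R) this is the theorem of Jin \cite{J1}. Under a pinching condition on the curvature, \cite{SZ2} and \cite{J2} describe bands of resonances below this curve. More is known for more regular boundaries. For analytic $X$ and (D), following Bardos--Lebeau--Rauch \cite{BLR}, Sj\"ostrand \cite{S1} showed that $S$ can be replaced by any number smaller than
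\[
\bar S=\lim_{T\to\infty}I(T)/T\ \ge S .
\]
Lascar--Lascar \cite{LL} extended this to Gevrey classes of order $s<3$. For smooth boundaries the optimal constant was left open in \cite[Remark 1]{J1}.

We find the optimal constant in the smooth category, together with the next term. For $M>0$ and $\lambda>1$ define
\begin{equation}\label{W}
W_M(\lambda)=\min_{0<T\le\log\lambda}\frac{\lambda^{1/3}I(T)+M\log\lambda}{T}\ \ge\ S\lambda^{1/3}+M .
\end{equation}

\begin{thm}\label{free}
Assume (R) or (D). For every $M>0$ there is $C$ such that there are no resonances in
\[
\Re\zeta>C,\qquad\Im\zeta>-W_M(\Re\zeta)+C .
\]
\end{thm}

To speak of generic obstacles, we identify $\cO$ with its support function $p$. These functions form an open subset of $C^\infty(\Sp^{n-1};\RR)$. A residual set is one that contains a dense $G_\delta$.

\begin{thm}\label{sharp}
Let $\omega(\lambda)$ be any positive function tending to $\infty$. There is a sequence of resonances with
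\[
\Re\zeta_j\to\infty,\qquad \Im\zeta_j>-W_{\omega(\Re\zeta_j)}(\Re\zeta_j)
\]
in each of the following situations:
\begin{itemize}
\item[(a)] $\cO$ is arbitrary, and $\gamma$ belongs to a residual subset of $C^\infty(X;\RR)$;
\item[(b)] the boundary condition is (D), or (R) with $\gamma$ any fixed smooth function of $\nu$ (for instance $\gamma=0$), and $\cO$ belongs to a residual set of obstacles.
\end{itemize}
\end{thm}

Evaluating $W_M$ (Lemma \ref{Wlem}) gives the following explicit statements. Here $\lambda=\Re\zeta$.

\begin{cor}\label{cor}
\begin{enumerate}
\item Suppose that $\sH^2Q>0$ wherever $Q|_{S^*X}$ is minimal. This holds for an open dense set of obstacles. Then for every $M$ there are no resonances in
\begin{equation}\label{ninth}
\lambda>C_M,\qquad\Im\zeta>-S\lambda^{1/3}-M\lambda^{1/9}(\log\lambda)^{2/3}.
\end{equation}
\item If $Q$ is not minimal along a whole complete geodesic, then $\bar S>S$, and for every $M$ there are no resonances in $\lambda>C_M$, $\Im\zeta>-S\lambda^{1/3}-M\log\lambda$. If it is, then $W_M=S\lambda^{1/3}+M$, so the region of \cite{J1} is optimal for generic $\gamma$.
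\item In both situations of Theorem \ref{sharp}, \eqref{ninth} fails for a residual set of data when $M$ is replaced by a given $\omega(\lambda)\to\infty$. In particular, generically
\[
\liminf_{j\to\infty}\frac{-\Im\zeta_j}{|\zeta_j|^{1/3}}=S
\]
over all resonances. For a generic smooth obstacle this is strictly less than $\bar S$.
\end{enumerate}
\end{cor}

\begin{rem}
By \cite{S1}, Theorem \ref{sharp}(b) cannot hold for every obstacle. We do not treat Gevrey classes of order $s\ge3$, and we do not count the resonances that we produce.
\end{rem}

Formula \eqref{W} has a simple interpretation. A creeping wave of frequency $\lambda$ is damped at the rate $\lambda^{1/3}a$. A smooth ripple on the boundary can reflect a fraction $\lambda^{-M}$ of it, for any $M$, and two ripples at distance $T$ form a cavity.

The proofs start from complex scaling up to the boundary (Section \ref{pre}). In Section \ref{airy} we reduce the scaled operator to a scalar operator on $X$. This is a simple one-band version of the reductions in \cite{SZ2,J2}. Theorem \ref{free} is proved in Section \ref{pf} with a polynomially bounded weight, which replaces the exponential weights of \cite{S1}. The second term in \eqref{ninth} corresponds, for the parameter $\lambda^{-1/3}$, to the scale $(h\log\frac1h)^{2/3}$ found in other problems by Bordeaux Montrieux \cite{BM} and Sj\"ostrand \cite{S2}. In Section \ref{lb} we show that the resolvent is not polynomially bounded beyond the curves $W_M$. In Section \ref{pert} we show that it must be polynomially bounded wherever resonances are absent for all small \emph{real} perturbations. That step draws on the use of determinants in \cite{S3}, on holomorphic families as in \cite{Ch}, and on Bernstein's argument for separate analyticity. Theorem \ref{sharp} follows in Section \ref{opt}. The Appendix contains the variational formula used in Section \ref{pert}.

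\section{Preliminaries}\label{pre}

\subsection{The function $W_M$}

\begin{lem}\label{Wlem}
We have $W_{M+K}\ge W_M+K$ for $K\ge0$. For large $\lambda$ and $1\le M\le\log\lambda$,
\begin{equation}\label{Wup}
W_M(\lambda)\le S\lambda^{1/3}+C\lambda^{1/9}(M\log\lambda)^{2/3}.
\end{equation}
Exactly one of the following holds:
\begin{itemize}
\item[(I)] $a=S$ along some complete geodesic, and $W_M=S\lambda^{1/3}+M$;
\item[(II)] $I(T)\ge(S+c)T$ for $T\ge T_0$ and some $c>0$, and $W_M\ge S\lambda^{1/3}+T_0^{-1}M\log\lambda$ for $\lambda>C_M$.
\end{itemize}
The hypothesis of Corollary \ref{cor}(1) is open and dense. It implies the reverse of \eqref{Wup}, with a constant $c>0$ independent of $M$, for $\lambda>C_M$.
\end{lem}

\begin{proof}
The first claim holds because $T\le\log\lambda$ in \eqref{W}. Starting from a minimum of $a$ gives $I(T)\le ST+CT^3$, and the choice $T^3=M\lambda^{-1/3}\log\lambda$ gives \eqref{Wup}. The function $I$ is superadditive. So either $I(T)=ST$ for all $T$, which by compactness is (I), or (II) holds.

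Under the hypothesis of Corollary \ref{cor}(1), there is $\tau_0>0$ such that each function $f(\tau)=a(\varphi^\tau\rho)-S\ge0$ satisfies $f\ge c$ or $f''\ge c$ on $[0,\tau_0]$. Hence $I(T)\ge ST+cT^3$ for $T\le\tau_0$, and $I(T)\ge(S+c)T$ for $T\ge\tau_0$. This gives the lower bound.

Openness follows from compactness. For density, parametrize $S^*X$ by orthonormal pairs $(\nu,\xi)$, extend $p$ homogeneously of degree one, and put $r_p=\langle p''(\nu)\xi,\xi\rangle$. Then $Q\ge1/r_p$, with equality at a maximum $(\nu_0,\xi_0)$ of $r_p$. Take an ellipsoid $p_1=\langle A\nu,\nu\rangle^{1/2}$ with distinct axes, the longest along $\xi_0$ and the shortest along $\nu_0$. Since $r_{p_1}\le\langle A\xi,\xi\rangle\langle A\nu,\nu\rangle^{-1/2}$, the maxima $(\pm\nu_0,\pm\xi_0)$ of $r_{p_1}$ are nondegenerate. So for $p+\epsilon p_1$ all minima of $Q$ are nondegenerate.
\end{proof}

Corollary \ref{cor} follows at once from this lemma and the two theorems.

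\subsection{The complex scaling method}

We use the coordinates $x=y+t\nu(y)$, $(y,t)\in X\times[0,\infty)$. Let $\cK>0$ be the shape operator, and let $\nabla$, $\dv$ act on $X$. Put
\[
\alpha=e^{i\pi/3},\qquad J=\det(1+\alpha t\cK),\qquad G=(1+\alpha t\cK)^{-2}.
\]
Replacing $t$ by $\alpha t$ in the bilinear form of $-\Delta-\zeta^2$ gives
\begin{equation}\label{b}
\mathfrak b(u,v)=\iint\big(\alpha^{-2}\partial_tu\,\partial_tv+G\nabla u\cdot\nabla v-\zeta^2uv\big)\,\alpha J\,dy\,dt-\int_X\gamma uv\,dy .
\end{equation}
With $z=h^2\zeta^2$, the form $\mathfrak p_z(u,v)=h^2\alpha^{-1}\mathfrak b(J^{-1/2}u,J^{-1/2}v)$ equals
\[
\iint\big(\alpha^{-2}h\partial_tu\,h\partial_tv+G\,h\nabla u\cdot h\nabla v+(h^2V-z)uv\big)\,dy\,dt-h^2\int_X\gamma_1uv\,dy .
\]
Here $V$ is bounded with all its derivatives, and $\gamma_1=\alpha^{-1}(\gamma-\frac12\tr\cK)$. Write $\|\cdot\|$ for $L^2$ norms, and let $\cH$ be the space with norm
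\[
\|u\|_\cH^2=\|u\|^2+\|h\partial_tu\|^2+\|\langle t\rangle^{-1}h\nabla u\|^2 .
\]
In case (D) we require $u|_{t=0}=0$. The form defines an operator $P-z:\cH\to\cH'$ which equals its transpose. Let $\cH^j$ be the Sobolev spaces of $\RR^n\setminus\cO$, transported to $L^2(dy\,dt)$. The boundary problem is uniformly elliptic on this scale, so elliptic regularity holds in $\cH^j$ with constants polynomial in $1/h$.

The eigenvalues of $G$ are of size $\langle t\rangle^{-2}$ and have arguments in $[-\frac{2\pi}3,0]$. Those of $-\Im G$ are $\sqrt3\,x(1+x/2)(1+x+x^2)^{-2}$, where $x/t$ is a principal curvature. Since $h^2\|u|_X\|^2\le2h\|u\|\|h\partial_tu\|$,
\begin{equation}\label{im}
\begin{split}
-\Im\mathfrak p_z(u,\bar u)={}&\tfrac{\sqrt3}2\|h\partial_tu\|^2+\langle(-\Im G)h\nabla u,h\nabla u\rangle+\Im z\,\|u\|^2\\
&+O(h)(\|u\|^2+\|h\partial_tu\|^2).
\end{split}
\end{equation}
Let $R=-h^2\Delta_X$. Choose smooth $\chi_0(t),\chi_1(t)\ge0$ with sum $1$, supported in $t<2$ and $t>1$ respectively. Put
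\[
\cE(u)=\|h\partial_tu\|^2+\|t^{1/2}\langle t\rangle^{-3/2}h\nabla u\|^2,\qquad
\cF(u)=\|\chi_0^{1/2}|R-1|^{1/2}u\|^2+\|\chi_1^{1/2}u\|^2 .
\]
The first two terms in \eqref{im} add up to a quantity comparable to $\cE(u)$, and
\begin{equation}\label{norm}
\|u\|_\cH^2\le C(\cE(u)+\cF(u)+\|u\|^2).
\end{equation}
Now test the form with $\chi_0\operatorname{sgn}(R-1)\bar u-\chi_1\bar u$. The operator $\operatorname{sgn}(R-1)$ commutes with $\partial_t$ and does not increase $\|h\nabla\cdot\|$. Moreover $G=1+O(t)$, and $G=O(t\langle t\rangle^{-3})$ for $t\ge1$. Therefore
\[
\cF(u)\le C\|(P-z)u\|_{\cH'}\|u\|_\cH+C\cE(u)+C(|z-1|+h)\|u\|^2 .
\]
Together with \eqref{im} this gives
\begin{equation}\label{basic}
\cE(u)+\cF(u)\le C\|(P-z)u\|_{\cH'}\|u\|_\cH+C(|z-1|+h)\|u\|^2 .
\end{equation}

Let $\Pi=\mathbf 1_{[0,K]}(R+(hD_t)^2+t^2)$, with the Neumann condition at $t=0$. Its rank is $N=O(h^{-n})$. Its range has a real orthonormal basis which is polynomially bounded in every $\cH^j$.

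\begin{prop}\label{scal}
There are $K$ and $c_0>0$ such that, for small $h$ and $|z-1|<c_0$:
\begin{enumerate}
\item $P-z-i\Pi:\cH\to\cH'$ has a uniformly bounded inverse;
\item if $\Im z\ge h^{2/3}$, then $\|(P-z)^{-1}\|_{\cH'\to\cH}\le Ch^{-2/3}$;
\item $z^{1/2}/h$ is a resonance if and only if $P-z$ is not injective.
\end{enumerate}
The constants are locally uniform in $\cO$ and $\gamma$.
\end{prop}

\begin{proof}
By symmetry, lower bounds imply invertibility.

(1) Let $\|u\|_\cH=1$, and suppose $\theta=\|(P-z-i\Pi)u\|_{\cH'}+|z-1|+h\le1$. By \eqref{im}, $\cE(u)+\|\Pi u\|^2\le C\theta$. Then \eqref{basic} gives $\cF(u)\le C\theta^{1/2}$. Cutting $u$ off in $2\le t\le3$ shows that $\|(1-\Pi)u\|\le CK^{-1/2}+\cF(u)^{1/2}$. For large $K$, \eqref{norm} forces $\theta\ge c$.

(2) By \eqref{im}, $h^{2/3}\|u\|^2\le C\|(P-z)u\|_{\cH'}\|u\|_\cH$. Now use \eqref{norm} and \eqref{basic}.

(3) This is the argument of Aguilar--Combes and Balslev--Combes \cite{AC,BC}. Let $\alpha$ vary near the arc $0\le\arg\alpha\le\pi/3$ of the unit circle, and write $P_\alpha$ for the operator. For $z$ near $1+ic_0/2$, the main terms of $\mathfrak p_z(u,\bar u)$ lie in a sector of opening less than $\pi$, so $P_\alpha-z$ is invertible. Let $f,g$ be of the form $\phi(y)t^je^{-At}$, and let $f_\alpha=f(y,\alpha t)$. The function
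\[
\alpha\iint g_\alpha(P_\alpha-z)^{-1}f_\alpha\,dy\,dt
\]
is holomorphic in $\alpha$ and constant for $\alpha>0$, hence constant. For $A$ large, depending on $h$, the unscaled resolvent continues to $|z-1|<c_0$ as a map $e^{-At/2}L^2\to e^{At/2}L^2$, with the same poles as the Green function (see \cite[Chapter 4]{DZ}). The $f$ span a dense subspace of $e^{-At/2}L^2$, and the $f_\alpha$ span a dense subspace of $L^2$. So the two resolvents have the same poles. By (1), $P-z$ is Fredholm of index zero.
\end{proof}

\subsection{Semiclassical calculus}\label{calc}

We follow \cite{Z}. For $0\le\delta<\frac12$, $S_\delta$ denotes compactly supported symbols on $T^*X$ with $\partial^\beta f=O(h^{-\delta|\beta|})$, and $\Psi_\delta$ denotes the corresponding operators. We write $\Psi\subset\Psi_0$ for operators whose symbols have expansions in powers of $h^{1/3}$. Their kernels are $O(h^{1-n}\langle\operatorname{dist}(y,y')/h\rangle^{-\infty})$, so they are uniformly bounded on $L^\infty$. We write $u\equiv v$ if $u-v=O(h^\infty)$, where $h$ may range over a sequence. We use two standard results.

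\emph{Sharp G\aa rding inequality.} If $0\le f\in S_\delta$, then $\Re\langle\Op(f)v,v\rangle\ge-Ch^{1-2\delta}\|v\|^2$.

\emph{Egorov's theorem} (\cite{BR}, \cite[Section 11.4]{Z}). Given $\delta\in(0,\frac12)$ and $B\in\Psi_0$, there is $c_1>0$ with the following property. For $0\le\tau\le c_1\log\frac1h$, the operator $e^{i\tau R/2h}Be^{-i\tau R/2h}$ is bounded in $\Psi_\delta$ and has symbol $\sigma(B)\circ\varphi^\tau$ modulo $h^{1-2\delta}S_\delta$. Here $\sH=\frac12H_{|\eta|^2}$ on all of $T^*X$.

\section{The Airy-type operator and reduction to the boundary}\label{airy}

Put $s=h^{-2/3}t$. For $Q>0$ consider $D_s^2+2sQ$ on $[0,\infty)$, with the Neumann condition in case (R) and the Dirichlet condition in case (D). Its lowest eigenvalues are $\mu_j(2Q)^{2/3}$, $j=1,2$. Its normalized ground state is
\[
\mathsf e(s,Q)=cQ^{1/6}Ai((2Q)^{1/3}s-\mu_1).
\]
Let $\Psi(\mathcal S)$ be defined like $\Psi$, with symbols taking values in Schwartz functions of $s\ge0$. An element $U$ acts boundedly from $L^2(X)$ to $\cH$ by $w\mapsto h^{-1/3}U(h^{-2/3}t)w$. Let $\Sigma=\{\frac12<|\eta|<2\}$, and let $\hat Q=-h^2\dv\cK\nabla$, which has principal symbol $Q$.

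\subsection{Intertwining}

\begin{prop}\label{inter}
There are $U\in\Psi(\mathcal S)$ and $B\in\Psi$, with principal symbols $\mathsf e(s,Q)$ and $b_0=\alpha^{-2}\mu_1(2Q)^{2/3}$ on $\Sigma$, such that $E=R+h^{2/3}B$ satisfies
\[
(PU-UE)\Theta=O(h^\infty):L^2(X)\to\cH'
\]
for every $\Theta\in\Psi$ microsupported in $\Sigma$. Note that $\Im b_0=-2a$.
\end{prop}

\begin{proof}
Let $\epsilon=h^{1/3}$. Since $-\alpha=\alpha^{-2}$, Taylor's formula in $t$ gives
\[
P\sim R+\epsilon^2\alpha^{-2}(D_s^2+2s\hat Q)+\sum_{j\ge2}\epsilon^{2j}s^jL_j+\epsilon^6\sum_{j\ge0}\epsilon^{2j}s^jV_j ,
\]
where the $L_j$ are semiclassical differential operators on $X$ and the $V_j$ are functions. Condition (R) reads $\partial_su+\epsilon^2\alpha^2\gamma_1u=0$.

Suppose that, microlocally near $\overline\Sigma$, $PU-UE=O(\epsilon^{j+2})$ and the boundary condition holds modulo $O(\epsilon^j)$. Commutators with $R$ are $O(\epsilon^3)$, so this is true for $j=1$ with $U=\Op(\mathsf e)$ and $B=\Op(b_0)$. Add $\epsilon^j\Op(u_j)$ to $U$ and $\epsilon^j\Op(b_j)$ to $B$. Both errors improve by a factor $\epsilon$ provided that
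\[
\big(\alpha^{-2}(D_s^2+2sQ)-b_0\big)u_j-b_j\mathsf e=f_j,\qquad\partial_su_j|_{s=0}=g_j ,
\]
where $f_j$, $g_j$ are determined by the previous steps. In case (D) the second condition is $u_j|_{s=0}=0$. The ground state is simple, so there is a unique solution $(u_j,b_j)$ with $u_j\perp\mathsf e$. It is Schwartz in $s$ and smooth in $(y,\eta)$. Borel summation and Green's formula finish the proof.
\end{proof}

Since $Q$ is even in $\eta$, both $U^*U$ and $U\tp U$ have principal symbol $1$ on $\Sigma$. The operator $U_X$, defined as $U(0)$ in case (R) and as $\partial_sU(0)$ in case (D), is elliptic on $\Sigma$.

\subsection{Approximate null solutions}

Fix $S'$ with $S<S'<S\mu_2/\mu_1$. Fix $\Theta\in\Psi$, microsupported in $\Sigma$ and microlocally equal to the identity near $S^*X$. In this subsection
\begin{equation}\label{zr}
z=1+O(h^{2/3}),\qquad-\Im z\le2S'h^{2/3}.
\end{equation}

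\begin{lem}\label{gap}
For small $h$, $\|u\|_\cH\le Ch^{-2/3}\|(P-z)u\|_{\cH'}+C\|\Theta U\tp u\|$.
\end{lem}

\begin{proof}
Otherwise there is a sequence with $\|u\|_\cH=1$, $\|(P-z)u\|_{\cH'}=o(h^{2/3})$ and $\Theta U\tp u\to0$. By \eqref{basic} and \eqref{norm}, $\cE(u)+\cF(u)=O(h^{2/3})$ and $\|u\|\ge c$.

Since $1\le R+|R-1|$, the squared $L^2$ norm of $u$ in $t\ge h^{1/3}$ is at most $C(h^{-1/3}\cE(u)+\cF(u))=o(1)$. Let $v=\chi(h^{-1/3}t)u$, where $\chi\in C_c^\infty$, $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. Then $v=u+o(1)$ in $L^2$. The bound on $\cF$ gives $v=\psi(R)v+o(1)$ for every $\psi\in C_c^\infty$ equal to $1$ near $1$. Also $\|h\partial_tv\|^2\le\|h\partial_tu\|^2+O(h)$, and $-\Im G\ge(1-o(1))\sqrt3\,t\cK$ on the support of $v$. So \eqref{im} gives
\begin{equation}\label{up}
\tfrac{\sqrt3}2\big(\|h\partial_tv\|^2+2\langle t\hat Qv,v\rangle\big)\le(2S'+o(1))h^{2/3}\|v\|^2 .
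\end{equation}

Take $f\in C_c^\infty(0,\infty)$ with $0\le f(x)\le(2x)^{1/3}$ and with equality near $Q(S^*X)$. Put $U_0=f(\hat Q)\mathsf e(s,\hat Q)$. By the spectral theorem for $\hat Q$,
\[
\|h\partial_tv\|^2+2\langle t\hat Qv,v\rangle\ge\mu_2h^{2/3}\big(\|f(\hat Q)v\|^2-\|U_0^*v\|^2\big).
\]
Near $S^*X$, the operators $U_0^*$ and $f(\hat Q)\Theta U\tp$ have the same principal symbol. Hence $U_0^*v\to0$. Also $\|f(\hat Q)v\|^2\ge(\min_{S^*X}(2Q)^{2/3}-o(1))\|v\|^2$. So the left side of \eqref{up} is at least $(2S\mu_2/\mu_1-o(1))h^{2/3}\|v\|^2$, a contradiction.
\end{proof}

Let $Z=(U\tp U)^{-1}\Theta U\tp$, where the inverse is a microlocal parametrix.

\begin{prop}\label{red}
Assume \eqref{zr}. Let $u$ be polynomially bounded in $\cH$, with $(P-z)u\equiv0$ in $\cH'$. Then $w=Zu$ is microlocalized on $S^*X$, and
\[
u\equiv Uw,\qquad(E-z)w\equiv0 .
\]
The same holds for functions with values in a Hilbert space.
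\end{prop}

\begin{proof}
By transposition, $U\tp P\equiv E\tp U\tp$ microlocally on $\Sigma$. The operator $E\tp-z$ is elliptic off $S^*X$. Hence $w_1=\Theta U\tp u$ is microlocalized on $S^*X$, and $(E\tp-z)w_1\equiv0$. Since $U\tp Uw\equiv w_1$, we have, microlocally on $\Sigma$,
\[
U\tp U(E-z)w\equiv U\tp(P-z)Uw\equiv(E\tp-z)w_1\equiv0 .
\]
So $(E-z)w\equiv0$. Then $u_1=u-Uw$ satisfies $(P-z)u_1\equiv0$ and $\Theta U\tp u_1\equiv0$. Lemma \ref{gap} gives $u_1\equiv0$. That lemma, once squared, can be summed over the components of a vector-valued function, and the rest of the proof is unchanged.
\end{proof}

\section{The pole-free region}\label{pf}

We prove Theorem \ref{free}. Let $W=W_M(\lambda)$ in case (II) of Lemma \ref{Wlem}, and $W=S\lambda^{1/3}=W_M(\lambda)-M$ in case (I). We first construct a function $m$ on $S^*X$ such that
\begin{equation}\label{m}
\lambda^{1/3}a-\frac{\sH m}{m}\ge W,\qquad c\lambda^{-1/3}\le m\le C\lambda^M,\qquad|\partial^\beta m|\le C_\beta\lambda^{|\beta|/3}m .
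\end{equation}
In case (I) take $m=1$. In case (II) take
\[
m(\rho)=\int_0^\infty\exp\Big(\int_0^T\big(W-\lambda^{1/3}a(\varphi^\tau\rho)\big)\,d\tau\Big)\,dT .
\]
For $T\le T_0$ the exponent lies between $-C\lambda^{1/3}T$ and $M\log\lambda$, by \eqref{W}. For $T\ge T_0$ it is at most $-c\lambda^{1/3}T$, by (II) and \eqref{Wup}. Derivatives of $\varphi^T$ grow at most exponentially in $T$, so the bounds on $m$ and $\partial^\beta m$ follow. Finally $\sH m=(\lambda^{1/3}a-W)m-1$. This proves \eqref{m}.

Let $\zeta=\lambda-i\beta$ run through resonances with $\lambda\to\infty$ and $0\le\beta\le W_M(\lambda)$. It suffices to show that $\beta\ge W-C$. Put $h=1/\lambda$, so that $z=h^2\zeta^2=1-2ih\beta+O(h^{4/3})$ satisfies \eqref{zr}. Propositions \ref{scal} and \ref{red} give $w$, microlocalized on $S^*X$, with $\|w\|\asymp1$ and $(E-z)w\equiv0$.

Extend $m$ homogeneously of degree $0$. In what follows all symbols are cut off to a neighborhood of $S^*X$, and all identities are microlocal near $S^*X$. Let $S(m)$ be the class $|\partial^\beta f|\le C_\beta h^{-|\beta|/3}m$. Since $m^{\pm1}$ are polynomially bounded, the composition formula of $\Psi_{1/3}$, expanded to high order, applies to $S(m)$ and $S(m^{-1})$. It shows that:
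\begin{itemize}
\item $\Op(m)$ has a parametrix with symbol in $m^{-1}+h^{1/3}S(m^{-1})$;
\item $[\Op(m),E]$ has symbol in $2ih\,\sH m+h^{4/3}S(m)$.
\end{itemize}
Thus $v=\Op(m)w$ satisfies $\|v\|\ge ch^{1/3}$. As $h\sH m/m\in h^{2/3}S_{1/3}$, it also satisfies
\[
\big\|\big(R-1+h^{2/3}B+2ih\beta+2ih\Op(\sH m/m)\big)v\big\|\le Ch\|v\| .
\]
In particular $\|(R-1)v\|\le Ch^{2/3}\|v\|$. Pairing with $v$ and taking the imaginary part gives
\[
\Re\langle\Op(f)v,v\rangle\le h^{1/3}(\beta+C)\|v\|^2,\qquad f=a-h^{1/3}\sH m/m\in S_{1/3}.
\]
The two terms of $f$ are homogeneous in $\eta$. Hence $f=f_0+(|\eta|^2-1)f_1$, where $f_0,f_1\in S_{1/3}$ and $f_0$ is the extension of $f|_{S^*X}$ of degree $0$. By \eqref{m}, $f_0\ge h^{1/3}W$. The sharp G\aa rding inequality and the bound on $(R-1)v$ now give
\[
\Re\langle\Op(f)v,v\rangle\ge h^{1/3}(W-C)\|v\|^2 .
\]
So $\beta\ge W-C$. \qed

\section{Lower bounds on the scaled resolvent}\label{lb}

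\begin{prop}\label{lower}
For every $C_0$ there is $C_1$ such that the following holds for small $h=1/\lambda$. Let $0\le\beta\le S'\lambda^{1/3}$ and $z_0=1-2ih\beta$. Suppose that $\|(P-z)^{-1}\|_{\cH'\to\cH}\le h^{-C_0}$ for
\begin{equation}\label{half}
|z-z_0|\le h^{1/3},\qquad\Im z\ge\Im z_0 .
\end{equation}
Then $\beta\le W_{C_1}(\lambda)$.
\end{prop}

\begin{proof}
\emph{Step 1: a creeping wave packet.} Fix $\rho\in S^*X$; all estimates are uniform in $\rho$. Apply Egorov's theorem with $\delta=1/60$ to $B(\tau)=e^{i\tau R/2h}Be^{-i\tau R/2h}$, for $0\le\tau\le c_1\log\lambda$. Let $b(\tau)=\sigma(B)(\varphi^\tau\rho)$, where $\sigma(B)=b_0+O(h^{1/3})$ is a symbol of $B$ modulo $O(h)$. Let $w_0$ be a normalized Gaussian coherent state at $\rho$, and define
\[
w_{j+1}(\tau)=-\tfrac i2h^{-1/3}\int_0^\tau\big(B(\tau')-b(\tau')\big)w_j(\tau')\,d\tau' .
\]
In the calculus $\Psi_{2/5}$, each $w_j$ is microlocalized in the ball of radius $h^{2/5}$ about $\rho$. On such balls the symbol of $B(\tau)-b(\tau)$ lies in $h^{2/5-\delta}S_{2/5}$. Since $\frac25-\delta-\frac13=\frac1{20}$, we get $\|w_j\|\le C_j(h^{1/20}\log\lambda)^j$. For a large integer $K$ put
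\[
v(\tau)=\exp\Big(-\tfrac i2h^{-1/3}\int_0^\tau b\Big)e^{-i\tau R/2h}\sum_{j\le K}w_j(\tau),\qquad\Phi(\tau)=e^{i\tau z_0/2h}Uv(\tau).
\]
The product of the two scalar exponentials has modulus
\begin{equation}\label{rho}
\varrho(\tau)=\exp\Big(\int_0^\tau\big(\beta-\lambda^{1/3}a(\varphi^{\tau'}\rho)\big)\,d\tau'+O(\tau)\Big).
\end{equation}
The sum defining $v$ telescopes when we apply $2hD_\tau+E$. Moreover $R$ commutes with the propagator, and $(R-1)w_j=O(h^{2/5})$. So Proposition \ref{inter} gives
\begin{equation}\label{packet}
\begin{gathered}
\|\Phi\|=(1+o(1))\varrho,\qquad\|\partial_\tau\Phi\|\le Ch^{-3/5}\varrho,\\
r:=(2hD_\tau+P-z_0)\Phi=O(h^{K/21})\varrho\quad\text{in }\cH' .
\end{gathered}
\end{equation}

\emph{Step 2: the resolvent bound limits its growth.} Let $\varrho$ attain its maximum over $[0,c_1\log\lambda]$ at $T$. We claim that $\varrho(T)\le Ch^{-C_0-1}$. This is clear if $T\le h^{1/3}$, so assume $T>h^{1/3}$. For real $x$ let
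\[
u(x)=\int_0^Te^{i(\tau-T)x/2h}\Phi(\tau)\,d\tau .
\]
Integration by parts gives
\begin{equation}\label{lap}
(P-z_0-x)u(x)=2ih\Phi(T)-2ihe^{-iTx/2h}\Phi(0)+\int_0^Te^{i(\tau-T)x/2h}r(\tau)\,d\tau .
\end{equation}
Let $\phi(x)=(1-ih^{-3/8}x)^{-\ell}$, with $\ell$ large. This is the characteristic function of a Gamma probability density $g$ on $(0,\infty)$ with mean $\ell h^{-3/8}$. By Fourier inversion and \eqref{packet},
\[
\int u(x)\phi(x)\,dx=4\pi h\int_0^{T/2h}g(\theta)\Phi(T-2h\theta)\,d\theta=4\pi h\big(\Phi(T)+o(1)\varrho(T)\big),
\]
because $\frac25>\frac38$ and $T/h\gg h^{-3/8}$.

We now estimate the same integral from above. For $\Im x\ge0$ we have $|\phi(x)|\le(h^{3/8}/|x|)^\ell$. So the region $|x|\ge h^{1/3}$ contributes $O(h^{\ell/24})\varrho(T)$. For $|x|\le h^{1/3}$ we solve \eqref{lap} for $u(x)$. The second and third terms on its right side contribute $O(h^{-C_0})$ and $O(h^{K/21-C_0})\varrho(T)$. In the first term we deform $[-h^{1/3},h^{1/3}]$ to the upper semicircle, and obtain $O(h^{\ell/24-C_0})\varrho(T)$. For large $K$ and $\ell$ the claim follows.

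By \eqref{rho}, the claim gives $\int_0^\tau(\beta-\lambda^{1/3}a(\varphi^{\tau'}\rho))\,d\tau'\le C\log\lambda$ for all $\rho$ and all $\tau\le c_1\log\lambda$. An interval of length at most $\log\lambda$ splits into $\lceil1/c_1\rceil$ such intervals. Hence $\beta\tau-\lambda^{1/3}I(\tau)\le C_1\log\lambda$ for all $\tau\le\log\lambda$. This says that $\beta\le W_{C_1}(\lambda)$.
\end{proof}

\section{Small perturbations and upper bounds on the resolvent}\label{pert}

\subsection{The perturbed operators}

In case (a) of Theorem \ref{sharp} we replace $\gamma$ by $\gamma+q$. In case (b) we replace $p$ by $p+q$, and we parametrize $X$ by $\nu\in\Sp^{n-1}$. With $\cR=\nabla_{\Sp}^2p+p=\cK^{-1}$ we have $dy=\det\cR\,d\nu$ and
\[
J\,dy=\det(\cR+\alpha t)\,d\nu,\qquad G\nabla u\cdot\nabla v=(\cR+\alpha t)^{-2}\nabla_{\Sp}u\cdot\nabla_{\Sp}v .
\]
So in both cases the form \eqref{b} depends holomorphically on complex $q$ that are small in $C^2$. We normalize it as before, using the \emph{unperturbed} factor $J^{-1/2}$. This gives a uniformly bounded holomorphic family of symmetric operators
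\[
\cP(z,q):\cH\to\cH',\qquad\cP(z,0)=P-z .
\]
For small real smooth $q$, $\cP(z,q)$ fails to be invertible exactly at the resonances of the perturbed problem, by Proposition \ref{scal}.

Let $\dot{\mathfrak p}_q$ be the bilinear form of $\partial_\epsilon\cP(z,\epsilon q)|_{\epsilon=0}$. The next lemma is proved in the Appendix.

\begin{lem}\label{had}
If $u,v\in\cH^2$ satisfy the boundary condition, then
\[
\dot{\mathfrak p}_q(u,v)=c\int_Xq\,\mathsf B(u,v)\,dy+r_q(u,(P-z)v)+r_q(v,(P-z)u).
\]
Here $c\ne0$ is a constant, and $r_q$ is a bilinear form on $\cH^1\times L^2$ of norm $O(\|q\|_{C^1})$. The expression $\mathsf B(u,v)$ is
\[
\begin{cases}
h^2uv&\text{in case (a)},\\
h^2\partial_tu\,\partial_tv&\text{in case (b) with (D)},\\
h\nabla u\cdot h\nabla v-zuv+h^2L_1(uv)&\text{in case (b) with (R)},
\end{cases}
\]
where $L_1$ is a first order differential operator on $X$, independent of $h$.
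\end{lem}

Write $\Pi=\iota\iota\tp$, where $\iota:\mathbb C^N\to L^2$ is given by the real basis of Section \ref{pre}. By Proposition \ref{scal}(1), $\tilde\cP=\cP-i\Pi$ has a bounded inverse for $|z-1|<c_0$ and small $q$. Put
\[
F=\tilde\cP^{-1}\iota,\qquad\sM(z,q)=1+i\iota\tp F .
\]
The symmetric $N\times N$ matrix $\sM$ is holomorphic and bounded, and $\cP F=\iota\sM$. The operator $\cP$ is invertible if and only if $\sM$ is. In that case
\begin{equation}\label{gr}
\cP^{-1}=\tilde\cP^{-1}-i\Gamma,\qquad\Gamma=F\sM^{-1}F\tp,\qquad\sM^{-1}=1-i\iota\tp\cP^{-1}\iota .
\end{equation}

\subsection{Stable absence of resonances}

\begin{prop}\label{upper}
Fix integers $\ell\ge5$ and $L\ge1$. There is $C_0$ such that the following holds for $\lambda=1/h\ge C_0$ and $-\lambda^{1/3}\le\beta\le S'\lambda^{1/3}$. Suppose that, for every real smooth $q$ with $\|q\|_{C^\ell}\le h^L$, the perturbed problem has no resonances in
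\[
|\Re\zeta-\lambda|\le\lambda^{1/2},\qquad\Im\zeta\ge-\beta-1 .
\]
Then $\|(P-z_1)^{-1}\|_{\cH'\to\cH}\le h^{-C_0}$, where $z_1=h^2\zeta_1^2$ and $\zeta_1=\lambda-i\beta$.
\end{prop}

\begin{proof}
\emph{Step 1: the second variation of the determinant.} We show that for real $q_1,q_2$,
\begin{equation}\label{det}
\big|\partial_{\epsilon_1}\partial_{\epsilon_2}\log\det\sM(z_1,\epsilon_1q_1+\epsilon_2q_2)\big|_{\epsilon=0}\big|\le h^{-C}\|q_1\|_{C^\ell}\|q_2\|_{C^\ell}.
\end{equation}
By polarization and homogeneity, it suffices to treat $q_1=q_2=q$ with $\|q\|_{C^\ell}=h^L$. Let $\zeta_0=\lambda+2i\lambda^{1/3}$ and $r=|\zeta_1-\zeta_0|\asymp\lambda^{1/3}$. Let $D(r')$ be the open disc of radius $r'$ about $\zeta_0$. The function $d(\zeta,\epsilon)=\det\sM(h^2\zeta^2,\epsilon q)$ is holomorphic on $D(r+1)\times\{|\epsilon|<3\}$, and $\log|d|\le CN$ there.

On $D(1)\times\{|\epsilon|<3\}$, Proposition \ref{scal}(2), a Neumann series and \eqref{gr} give $\|\sM^{-1}\|\le Ch^{-2/3}$. So $\log|d|\ge-CN\log\lambda$ on this set. Thus $f=\log(d/d(\zeta_0,0))$ is holomorphic there, with $f(\zeta_0,0)=0$ and $\Re f\le h^{-C}$. By the Borel--Carath\'eodory inequality,
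\[
|f|\le h^{-C}\quad\text{on }D(\tfrac12)\times\{|\epsilon|\le2\}.
\]
For $\epsilon\in[-1,1]$ the hypothesis says that $d(\cdot,\epsilon)$ has no zeros in $D(r+1)$. So $f(\cdot,\epsilon)$ continues to this disc, and the same inequality gives
\[
|f|\le h^{-C}\quad\text{on }D(r+\tfrac12)\times[-1,1].
\]
Expand in Chebyshev polynomials: $f(\zeta,\cos\theta)=\sum_{j\ge0}c_j(\zeta)\cos j\theta$. The $c_j$ are holomorphic. The last two bounds give $|c_j|\le h^{-C}2^{-j}$ on $D(\frac12)$ and $|c_j|\le h^{-C}$ on $D(r+\frac12)$. We have $\log(1+\frac1{2r})/\log(2r+1)\ge h$. So the three circles theorem gives $|c_j(\zeta_1)|\le h^{-C}2^{-jh}$. Therefore
\[
|\partial_\epsilon^2f(\zeta_1,0)|\le\sum_jj^2|c_j(\zeta_1)|\le h^{-C},
\]
which proves \eqref{det}.

\emph{Step 2: the large part of the resolvent.} From now on $z=z_1$, and all operators are taken at $q=0$. Suppose that the proposition is false. By \eqref{gr}, there is a sequence $h\to0$ along which $\Lambda=\|\sM^{-1}\|$ satisfies $\Lambda^{-1}=O(h^\infty)$. Let
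\[
\sk=\Lambda^{-1}\sum_{i,j}(\sM^{-1})_{ij}F_i\otimes F_j
\]
be the kernel of $\Lambda^{-1}\Gamma$. It is symmetric, and \eqref{gr} gives $\|\sk\|_{L^2}\ge c$. By elliptic regularity for the columns $F_i$, it is polynomially bounded in every $\cH^j\otimes\cH^j$. It satisfies the boundary condition in each variable. Since $(P-z)\Gamma=\iota F\tp$, we have $(P-z)\sk\equiv0$ in each variable, in all these norms.

Apply Proposition \ref{red} in each variable. We get $\sk\equiv(U\otimes U)w$, where $w=(Z\otimes Z)\sk$ is microlocalized on $S^*X\times S^*X$ and solves $(E-z)w\equiv0$ in each variable. By interpolation, $\sk\equiv(U\otimes U)w$ also holds in $C^\infty$ near $t=t'=0$. Let $\kappa(y,y')$ be the restriction to $t=t'=0$ of $\sk$ in case (R), and of $\partial_t\partial_{t'}\sk$ in case (D). Modulo $O(h^\infty)$, $\kappa$ is a negative power of $h$ times $(U_X\otimes U_X)w$. As $U_X$ is elliptic on $\Sigma$, we obtain, in each variable,
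\begin{equation}\label{kap}
\|\kappa\|\ge c,\qquad\kappa\equiv\Theta\kappa,\qquad(R-z+h^{2/3}B')\kappa\equiv0,
\end{equation}
for some $B'\in\Psi$.

Next we use \eqref{det}. Its left side is the modulus of
\[
\tr(\sM^{-1}\partial_1\partial_2\sM)-\tr(\sM^{-1}\partial_1\sM\,\sM^{-1}\partial_2\sM).
\]
By the Cauchy estimates, the first term is $O(N\Lambda)\|q_1\|_{C^2}\|q_2\|_{C^2}$. Since $\partial_j\sM=-iF\tp(\partial_j\cP)F$, the second term, with its sign, equals $\Lambda^2(\dot{\mathfrak p}_{q_1}\otimes\dot{\mathfrak p}_{q_2})(\sk,\sk)$. We divide by $\Lambda^2$ and apply Lemma \ref{had}. The terms containing $r_q$ are negligible, so
\[
\iint q_1(y)q_2(y')\,(\mathsf B\otimes\mathsf B)(\sk,\sk)\,dy\,dy'=O(h^\infty)\|q_1\|_{C^\ell}\|q_2\|_{C^\ell}.
\]
Take for $q_1,q_2$ real eigenfunctions of $\Delta_X$. This shows that $(\mathsf B\otimes\mathsf B)(\sk,\sk)\equiv0$ in a fixed negative Sobolev space on $X\times X$. All its derivatives are polynomially bounded, so by interpolation
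\begin{equation}\label{BB}
(\mathsf B\otimes\mathsf B)(\sk,\sk)\equiv0\quad\text{in }C^\infty(X\times X).
\end{equation}

\emph{Step 3: the contradiction.} In case (a), and in case (b) with (D), \eqref{BB} says that $\kappa^2\equiv0$. This contradicts \eqref{kap}.

It remains to treat case (b) with (R). Choose normal coordinates in both factors, centered at a maximum point of $|\kappa|$, and put
\[
f_h(x,x')=\kappa(hx,hx')/\kappa(0,0).
\]
By \eqref{kap} and the $L^\infty$ boundedness of $\Psi$, all derivatives of $f_h$ are uniformly bounded. A subsequence converges in $C^\infty_{\rm loc}(\RR^{2n-2})$ to a bounded function $f$ with
\[
f(0)=1,\qquad(\Delta_x+1)f=(\Delta_{x'}+1)f=0 .
\]
In the limit $\mathsf B(u,v)$ becomes $\nabla u\cdot\nabla v-uv$. For solutions of $(\Delta+1)u=0$ this equals $\frac12\Delta(uv)$. So \eqref{BB} gives $\Delta_x\Delta_{x'}(f^2)=0$, and hence
\[
\supp\hat f\subset\{|\xi|=|\xi'|=1\},\qquad\supp(\hat f*\hat f)\subset\{|\xi||\xi'|=0\}.
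\]
The theorem of supports \cite[Theorem 4.3.3]{Ho} states that, for compactly supported distributions, the convex hull of $\supp(g_1*g_2)$ is the sum of the convex hulls of $\supp g_1$ and $\supp g_2$. Let $(\xi,\xi')$ be an extreme point of the convex hull of $\supp\hat f$. It lies in $\supp\hat f$, and $(2\xi,2\xi')$ lies in $\supp(\hat f*\hat f)$. This is impossible.
\end{proof}

\section{Optimality of the region}\label{opt}

We prove Theorem \ref{sharp}. By a datum we mean $\gamma$ in case (a) and $p$ in case (b). Since $W_M$ increases with $M$, we may assume that $\omega$ is continuous and nondecreasing, and that $\omega(\lambda)\le\log\lambda$ for large $\lambda$. For $j\ge2$ let $\mathcal U_j$ be the interior of the set of data having a resonance in
\[
\mathcal Z_j=\{\Re\zeta>j,\ \Im\zeta>-W_{\omega(\Re\zeta)}(\Re\zeta)\},
\]
where $W$ is computed from the datum. It suffices to show that each $\mathcal U_j$ is dense.

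Suppose that $\mathcal U_j$ misses a neighborhood of some datum, which we take as the unperturbed problem. Resonances in $\mathcal Z_j$ with large real part are zeros of $\det\sM(\cdot,q)$. So they persist under small changes of $q$, by Hurwitz's theorem, and $W$ depends continuously on $q$. Hence there are $\ell\ge5$, $\epsilon_0>0$ and $\lambda_0$ such that, for real smooth $q$ with $\|q\|_{C^\ell}\le\epsilon_0$, the perturbed problem has no resonances in its region $\mathcal Z_j\cap\{\Re\zeta>\lambda_0\}$.

For large $\lambda=1/h$ put
\[
M=\tfrac12\omega(\lambda/2),\qquad\beta=W_M(\lambda).
\]
By \eqref{Wup}, $\beta=(S+o(1))\lambda^{1/3}$. Denote perturbed quantities by a superscript $q$. By Gronwall's inequality for the geodesic flow there is $L\ge2$ such that $|I^q(T)-I(T)|\le hT$ whenever $\|q\|_{C^\ell}\le h^{L-1}$ and $T\le2\log\lambda$. If $|\lambda'-\lambda|\le2\lambda^{2/3}$, then $\lambda'^{1/3}=\lambda^{1/3}+O(1)$ and $\log\lambda'=\log\lambda+O(\lambda^{-1/3})$. For such $q$ and $\lambda'$, \eqref{W} and Lemma \ref{Wlem} give
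\[
W^q_{\omega(\lambda')}(\lambda')\ge W_{2M-1}(\lambda)-C\ge\beta+M-C' .
\]
So none of these perturbed problems has a resonance in
\[
|\Re\zeta-\lambda|\le2\lambda^{2/3},\qquad\Im\zeta\ge-\beta-M/2 .
\]

Let $z$ satisfy \eqref{half} and put $\zeta_1=\lambda z^{1/2}$. Then $|\Re\zeta_1-\lambda|\le\lambda^{2/3}$ and $\Im\zeta_1\ge-\beta-C$. We use the semiclassical parameter $1/\Re\zeta_1$, which changes norms only by bounded factors. If $\Im\zeta_1\ge(\Re\zeta_1)^{1/3}$, then Proposition \ref{scal}(2) applies at $\zeta_1$. Otherwise Proposition \ref{upper} applies, because $M\to\infty$. Thus $\|(P-z)^{-1}\|\le h^{-C_0}$ on the half-disc \eqref{half}, with $C_0$ independent of $\lambda$. Proposition \ref{lower} now gives
\[
W_M(\lambda)=\beta\le W_{C_1}(\lambda),
\]
with $C_1$ independent of $\lambda$. Once $M>C_1$, this contradicts Lemma \ref{Wlem}. \qed

\section{Appendix}

We prove Lemma \ref{had}, which is Hadamard's variational formula for the scaled operator. Case (a) is immediate from \eqref{b}.

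In case (b), the point with coordinates $(\nu,t)$ is $\nabla p(\nu)+t\nu$, where $p$ is extended homogeneously of degree one. Under $p\mapsto p+\epsilon q$ it moves with velocity $q\nu+\nabla_\Sp q$. After scaling, this vector field is
\[
Y=q\,\alpha^{-1}\partial_t+Y',\qquad Y'=(\cR+\alpha t)^{-1}\nabla_\Sp q\cdot\nabla_\Sp .
\]
Let $\mathfrak b_0$ be the double integral in \eqref{b}. Then
\begin{equation}\label{rey}
\dot{\mathfrak b}_0(u,v)=-\int_Xq\big(\alpha^{-2}\partial_tu\,\partial_tv+\nabla u\cdot\nabla v-\zeta^2uv\big)\,dy-\mathfrak b_0(Yu,v)-\mathfrak b_0(u,Yv).
\end{equation}
Indeed, for $\alpha>0$ and $u,v\in C_c^\infty(X\times[0,\infty))$ this is the formula for differentiating an integral over a moving domain. Both sides are holomorphic in $\alpha$, so it holds for $\alpha=e^{i\pi/3}$. It extends by density to $u,v\in J^{-1/2}\cH^2$.

By Green's formula, $-\mathfrak b_0(Yu,v)$ is the sum of $\int_X(Yu)\,\alpha^{-1}\partial_tv\,dy$ and of an interior integral of $Yu$ against the scaled operator applied to $v$. After normalization, the interior integral is $r_q(u,(P-z)v)$. The same applies with $u$ and $v$ exchanged. It remains to collect the boundary terms.

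In case (D) we have $Yu=q\alpha^{-1}\partial_tu$ on $X$. The boundary terms add up to $\alpha^{-2}\int_Xq\,\partial_tu\,\partial_tv\,dy$.

In case (R) we have $\alpha^{-1}\partial_tu=-\gamma u$ on $X$, and the variation of $dy$ is $(\dv Y'+q\tr\cK)\,dy$. Including the variation of the last term of \eqref{b}, the boundary terms add up to
\[
-\int_Xq\big(\nabla u\cdot\nabla v-\zeta^2uv+(\gamma\tr\cK-\gamma^2)uv\big)\,dy-\int_X\gamma\dv(uvY')\,dy .
\]
The last term, with its sign, equals $\int_X(Y'\gamma)uv\,dy$. Since $Y'\gamma$ is linear in $\nabla q$, one more integration by parts turns it into the integral of $q$ against a first order operator applied to $uv$. Multiplying by $h^2\alpha^{-1}$ and using $J=1$ on $X$ proves the lemma. \qed

\end{document}
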